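\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,bm}
\usepackage[left=3cm,right=3cm,top=2cm,bottom=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
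\newcommand{\bj}{\mathbf{j}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\al}{{\bm\alpha}}
\newcommand{\ga}{{\bm\gamma}}
\newcommand{\et}{{\bm\eta}}
\newcommand{\bt}{{\bm\tau}}
\newcommand{\vol}{\operatorname{vol}}

\title[Hyperbolic and other solid shrinking targets]{Hyperbolic and other solid shrinking targets for $\Z^m$ actions on tori: a zero-one law on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a zero-one law, with a necessary and sufficient criterion, for every minimal $\Z^m$ action by translations on a torus and every nested family of open solid targets. This class of targets includes balls, rectangles and the hyperbolic regions of multiplicative approximation. The same criterion holds on every nondegenerate manifold, which solves problems posed by Beresnevich, Simmons and Velani (2025). We deduce a multiplicative version of Kurzweil's theorem and answer a question of Harrap (2012): the vectors that obey the divergence law for all monotonic hyperbolic targets form a set of full measure, whereas for balls they form a null set. The main tool is a covering theorem for unions of boxes modulo an arbitrary lattice.
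\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A real $m\times n$ matrix $\al$ defines an action of $\Z^m$ on the torus $\T^n=\R^n/\Z^n$, in which $\ba\in\Z^m$ translates by $\ba\al$. The shrinking target problem for this action asks whether the orbit of the origin enters infinitely many members of a given family of decreasing neighbourhoods of a typical point $\ga$. In number theory this is inhomogeneous approximation with a fixed matrix, or \emph{twisted} approximation. Write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the distance to the nearest integer point. Throughout, $\psi:[1,\infty)\to(0,\infty)$ is non-increasing. Let $W_\al(\psi)$ be the set of $\ga$ such that $\|\ba\al-\ga\|<\psi(|\ba|)$ for infinitely many $\ba\in\Z^m$. The basic result is due to Kurzweil \cite{Kurzweil}.

\begin{theorem}[Kurzweil]\label{thm:kurzweil}
The set $W_\al(\psi)$ has full Lebesgue measure for every $\psi$ with $\sum_q q^{m-1}\psi(q)^n=\infty$ if and only if $\al$ is badly approximable.
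\end{theorem}

Thus, for almost every $\al$, the volumes of the targets do not decide the question. For the critical function $\psi(q)=\varepsilon q^{-m/n}$, full measure was obtained by D.\,H.~Kim \cite{Kim} for irrational numbers and by Shapira \cite{Shapira} for non-singular matrices. Beresnevich, Datta, Ghosh and Ward \cite{BDGW}, whose paper is our starting point, extended this to weighted rectangles and to the $S$-arithmetic setting. An exact criterion for general $\psi$ was found by Fuchs and D.\,H.~Kim \cite{FK} when $m=n=1$. Recently T.~Kim and Neckrasov \cite{KN} found one for every matrix, when the targets are balls, $\psi$ is dyadically regular and the measure is Lebesgue measure.

Two natural problems lie outside these results. The first concerns non-convex targets, above all the hyperbolic ones of multiplicative approximation. It was raised by Harrap \cite{Harrap}. The second is to restrict $\ga$ to a submanifold. It was raised by Moshchevitin, Rao and Shapira \cite{MRS} and developed by Beresnevich, Simmons and Velani \cite{BSV}. The latter authors treat balls on analytic nondegenerate manifolds. They prove a convergence theorem for doubling $\psi$ under a bound on a Diophantine exponent of $\al$, and a divergence theorem for Hardy $L$-functions $\psi$ and a null set of matrices. See also \cite{Zhao} concerning analyticity.

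We settle both problems with a single theorem, which needs no regularity of the rate of approximation and no condition on $\al$ beyond density of the orbit. Unlike \cite{BDGW}, we work over the reals only.

\subsection{Hyperbolic targets: a special case}
We call $\al$ \emph{irrational} if $\Z^m\al$ is dense in $\T^n$. By Kronecker's theorem this means that $\by\al^T\notin\Z^m$ for all non-zero $\by\in\Z^n$. Following \cite{KM}, a map $\bff$ from an open subset of a Euclidean space to $\R^n$ is \emph{nondegenerate at} $\bx_0$ if, for some $l$, it is $C^l$ near $\bx_0$ and its partial derivatives at $\bx_0$ of orders $1,\dots,l$ span $\R^n$. A \emph{nondegenerate manifold} is one parametrised by such a map which is nondegenerate almost everywhere. Null sets on it are defined by the parametrisation. The space $\R^n$ itself is an example.

Let $m=1$, $n\ge2$ and $\al=(\alpha_1,\dots,\alpha_n)$. Put
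$$
W^\times_\al(\psi):=\Big\{\ga:\ \prod_{i=1}^n\|q\alpha_i-\gamma_i\|<\psi(|q|)\ \text{ for infinitely many }q\in\Z\setminus\{0\}\Big\}.
$$
The relevant volume sum is that of Gallagher's theorem \cite{Gallagher}, namely
\begin{equation}\label{eq:gal}
\sum_{q\ge1}\psi(q)(\log q)^{n-1}.
\end{equation}
Let $\lambda$ denote Lebesgue measure on $\T^n$. For $N\ge2$ let $\psi_0(N):=N^{-1}(\log N)^{1-n}$ and
$$
U_N(\al):=\Big\{\ga\in\T^n:\ \min_{|q|\le N}\prod_{i=1}^n\|q\alpha_i-\gamma_i\|<\psi_0(N)\Big\}.
$$
The following is the multiplicative counterpart of Theorem~\ref{thm:kurzweil}.

\begin{theorem}\label{thm:mult}
Let $n\ge2$ and let $\al\in\R^n$ be irrational. The following are equivalent.
\begin{enumerate}
\item[(i)] $\lambda(W^\times_\al(\psi))=1$ for every $\psi$ for which \eqref{eq:gal} diverges.
\item[(ii)] For every such $\psi$, almost every point of every nondegenerate manifold in $\R^n$ lies in $W^\times_\al(\psi)$.
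\item[(iii)] $\liminf_{N\to\infty}\lambda(U_N(\al))>0$.
\end{enumerate}
These conditions hold for Lebesgue almost every $\al$. They also hold whenever
\begin{equation}\label{eq:mad}
\inf_{q\ge1}\ q(\log 2q)^{n-1}\|q\alpha_1\|\cdots\|q\alpha_n\|>0.
\end{equation}
If \eqref{eq:gal} converges, then for every $\al\in\R^n$ the set $W^\times_\al(\psi)$ is null on every nondegenerate manifold.
\end{theorem}

For a fixed $\psi$, full Lebesgue measure for almost every $\al$ follows from a doubly metric theorem, see \cite{Harrap}. The point here is that the exceptional set of $\al$ does not depend on $\psi$, which is false for balls by Theorem~\ref{thm:kurzweil}.

For $n=2$, Harrap \cite[\S3]{Harrap} asked whether the set of $\al$ satisfying (i) is the set of counterexamples to Littlewood's conjecture, or else the larger set $\mathbf{Mad}$ of \cite{BV}, which is defined by \eqref{eq:mad}. He noted that even the inclusion of the former set seemed non-trivial. (He uses the series $\sum\psi\log(1/\psi)$, which is equivalent to \eqref{eq:gal} for monotonic $\psi\le\frac12$.) By Theorem~\ref{thm:mult}, both sets are included in it, and neither equals it, since both are null.

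\section{The general setup and the main theorem}\label{sec:setup}

Let $m,n\ge1$ and $d=m+n$. Fix positive weights $\et=(\eta_1,\dots,\eta_m)$ with sum $m$, and write $|\ba|_\et:=\max_j|a_j|^{1/\eta_j}$, as in \cite{BDGW}. For $\br\in(0,1]^n$ put $R(\br):=\prod_i[-r_i,r_i]$.

\begin{definition}
A set $T\subset[-1,1]^n$ is \emph{solid} if $\bz\in T$ and $|z_i'|\le|z_i|$ for all $i$ imply $\bz'\in T$. A \emph{family of targets} is a family $\cT=(T_H)_{H\ge1}$ of solid, relatively open subsets of $[-1,1]^n$ such that $T_{H'}\subset T_H$ for $H'\ge H$. We let $W_\al(\cT)$ be the set of $\ga\in\R^n$ such that
$$
\ba\al-\bb-\ga\in T_{|\ba|_\et}
$$
for infinitely many $(\ba,\bb)\in\Z^{m+n}$ with $\ba\ne\bm0$. We also regard it as a subset of $\T^n$.
\end{definition}

Solidity is the symmetric form of Gallagher's property~P \cite{Gallagher}. Balls, rectangles with $n$ unrelated monotonic side lengths, and hyperbolic regions all give families of targets. So do their finite unions and intersections.

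The matrix enters our criterion through the homogeneous quantity
$$
\Phi_\al(H,\br):=\frac{H^m\,r_1\cdots r_n}{\#\{(\ba,\bb)\in\Z^{m+n}:\ |\ba|_\et\le H,\ \ba\al-\bb\in R(\br)\}}\,.
$$
For cubes and equal weights this is the summand introduced in \cite{KN}.

\begin{definition}
The family $\cT$ is \emph{$\al$-summable} if there is a finite or infinite sequence $(H_k,\br_k)\in[1,\infty)\times(0,1]^n$ such that
\begin{equation}\label{eq:summable}
T_H\subset\bigcup_{k:\,H_k\ge H}R(\br_k)\quad\text{for all }H\ge1\qquad\text{and}\qquad\sum_k\Phi_\al(H_k,\br_k)<\infty .
\end{equation}
\end{definition}

We say that a Borel probability measure $\mu$ on $\T^n$ has \emph{Fourier decay} if, for some $\delta>0$, we have $\widehat\mu(\by)=O(|\by|^{-\delta})$ for $\by\in\Z^n\setminus\{\bm0\}$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\al$ be a real $m\times n$ matrix and $\cT$ a family of targets. Let $\mu$ be a measure with Fourier decay and $\cM\subset\R^n$ a nondegenerate manifold.
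\begin{enumerate}
\item[(a)] If $\cT$ is $\al$-summable, then $\mu(W_\al(\cT))=0$, and almost no point of $\cM$ lies in $W_\al(\cT)$.
\item[(b)] If $\cT$ is not $\al$-summable and $\al$ is irrational, then $\mu(W_\al(\cT))=1$, and almost every point of $\cM$ lies in $W_\al(\cT)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Irrationality cannot be dropped in (b), as $\al=0$ and a small constant target show. The criterion involves neither $\mu$ nor $\cM$. Hence, for irrational $\al$, any result on the Lebesgue measure of $W_\al(\cT)$ passes to all nondegenerate manifolds. This applies to the series criterion of \cite{KN} and to the weighted Kurzweil theorem of \cite{Harrap}.
\end{remark}

For balls we obtain the following statement. Its first sentence reduces the General Problem of \cite{BSV} to the case of $\R^n$, and the rest solves Problems~A and~C of that paper.

\begin{corollary}\label{cor:balls}
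Let $\al$ be any real $m\times n$ matrix and $\cM$ any nondegenerate manifold. If $\psi\to0$, then $W_\al(\psi)$ is either null both in $\R^n$ and on $\cM$, or of full measure in both. In particular:
\begin{enumerate}
\item[(a)] $W_\al(\psi)$ is null on $\cM$ whenever $\sum q^{m-1}\psi(q)^n$ converges;
\item[(b)] $W_\al(\psi)$ has full measure on $\cM$ for every $\psi$ for which this series diverges if and only if $\al$ is badly approximable.
\end{enumerate}
\end{corollary}

Next let $\bt=(\tau_1,\dots,\tau_n)$ be positive weights with sum $m$, and $|\bz|_\bt:=\max_i|z_i|^{1/\tau_i}$. Let $P_k$ be the number of $(\ba,\bb)\in\Z^{m+n}$ with $|\ba|_\et\le2^k$ and $|\ba\al-\bb|_\bt\le2^{-k}$.

\begin{corollary}\label{cor:bad}
For every $\al$ and almost every point $\ga$ of any nondegenerate manifold,
$$
\liminf_{|\ba|_\et\to\infty}\ |\ba|_\et\min_{\bb\in\Z^n}|\ba\al-\bb-\ga|_\bt=
\begin{cases}0&\text{if }\sum_k1/P_k=\infty,\\ \infty&\text{if }\sum_k1/P_k<\infty.\end{cases}
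$$
\end{corollary}

For equal weights and $\cM=\R^n$ this is \cite[Proposition~2.2]{KN}. If $\al$ is $(\bt,\et)$-non-singular, then $P_k$ is bounded along a subsequence, and we recover the real case of the theorem of \cite{BDGW}. The corollary also completes the solution of Problem~B of \cite{BSV}, where non-singular and very singular matrices were treated.

Section~\ref{sec:sketch} outlines the argument. Section~\ref{sec:aux} proves the covering theorem on which it rests. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proofmain}, and Theorem~\ref{thm:mult} in Section~\ref{sec:proofmult}.

\section{A sketch of the proof of Theorem~\ref{thm:main}}\label{sec:sketch}

We write $X\ll Y$ if $X\le CY$ for a constant $C$, and $X\asymp Y$ if $X\ll Y\ll X$. Consider the unimodular lattice and the boxes
\begin{equation}\label{eq:lattice}
\Lambda_\al:=\{(\ba,\ba\al-\bb):(\ba,\bb)\in\Z^{m+n}\},\qquad
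B(H,\br):=\prod_{j=1}^m[-H^{\eta_j},H^{\eta_j}]\times R(\br).
\end{equation}
We must decide whether $(\bm0,\ga)$ lies in $B+\Lambda_\al$ for boxes $B=B(H,\br)$ with $R(\br)\subset T_H$ and $H$ arbitrarily large. For one box this event has Lebesgue measure $\asymp\Phi_\al(H,\br)\asymp1/D(B)$, where $D(B)$ counts the points of the dual lattice in the dual box. So for $\mu=\lambda$, part (a) is the Borel--Cantelli lemma.

For balls of regularly decreasing radius the boxes form a one-parameter family, and the events are quasi-independent on average \cite{KN}. A general target contains boxes of many shapes, and a great many of the events may be trapped in a single small event $S+\Lambda_\al$, where $S$ is a larger box. We show that this is the only obstruction. As in Frostman's lemma \cite[Chapter~8]{Mattila}, we place as much mass as possible on the boxes, subject to the condition that those inside any box $S$ receive at most $1/D(S)$. We then show that the resulting weighted sum of events has a second moment of the right order.

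The use of a weighted second moment follows Lyons \cite{Lyons}, and the constraint resembles the `spread' condition of \cite{FKNP}. In such arguments one usually loses a logarithm, which would ruin an exact criterion. Here nothing is lost, because the correlations of each box are governed by a bounded number of rational subspaces (Lemma~\ref{lem:stable}).

To pass to $\mu$ we use its Fourier decay, a familiar device in metric number theory (see for instance \cite{PVZZ}). Boxes whose duals contain unusually many short lattice vectors fall into few classes and can be discarded. The frequencies attached to the other boxes form a very sparse set, so the corresponding characters are almost orthogonal in $L^2(\mu)$. Neither step needs a Diophantine condition.

\section{An auxiliary result: unions of boxes modulo a lattice}\label{sec:aux}

In this section $\Lambda\subset\R^d$ is an arbitrary unimodular lattice, $\Lambda^*$ is its dual, and \emph{all implied constants depend on $d$ only}. A \emph{box} is a set $B=\prod_{i=1}^d[-s_i,s_i]$ with $0<s_i<\infty$. Put
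$$
B^*:=\prod_{i=1}^d[-s_i^{-1},s_i^{-1}],\qquad D(B):=\#(B^*\cap\Lambda^*),
$$
and let $E(B)$ be the image of $B$ in $\R^d/\Lambda$. Note that $D(B)$ does not increase when $B$ is enlarged. The \emph{join} of finitely many boxes is the smallest box containing them. Its dual is the intersection of their duals. We write $B\vee B'$ for the join of two boxes.

Let $\cF$ be a finite family of boxes and $E(\cF):=\bigcup_{B\in\cF}E(B)$. A family $\cS$ of boxes \emph{covers} $\cF$ if each member of $\cF$ is contained in a member of $\cS$. The \emph{content} of $\cF$ is
$$
\cC(\cF):=\inf\Big\{\sum_{S\in\cS}\frac1{D(S)}:\ \cS\text{ covers }\cF\Big\}.
$$
It is monotonic and subadditive in $\cF$, and is at most $1$.

\begin{theorem}\label{thm:cover}
There are constants $C_0\ge1$ and $\varepsilon_0>0$, depending only on $d$, such that the following hold for every finite family $\cF$ of boxes.
\begin{enumerate}
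\item[(a)] The Haar measure of $E(\cF)$ is $\asymp\cC(\cF)$.
\item[(b)] Let $\Sigma:=\Lambda^*\cap\bigcup_{B\in\cF}C_0B^*$. If a probability measure $\mu$ on $\R^d/\Lambda$ satisfies
\begin{equation}\label{eq:orth}
\sum_{\xi\in\Sigma\setminus\{\xi_0\}}|\widehat\mu(\xi-\xi_0)|\le\varepsilon_0\qquad\text{for all }\xi_0\in\Sigma,
\end{equation}
then $\mu(E(\cF))\gg\cC(\cF)$.
\end{enumerate}
\end{theorem}

\subsection{Counting lattice points}
Let $\Gamma$ be a lattice in a real vector space of dimension at most $d+1$, and let $K$ be a convex body symmetric about the origin. We use two standard facts. First,
\begin{equation}\label{eq:doubling}
\#(tK\cap\Gamma)\ll t^{d+1}\,\#(K\cap\Gamma)\qquad(t\ge1),
\end{equation}
since $tK$ is covered by $O(t^{d+1})$ translates of $\frac12K$, and each contains at most $\#(K\cap\Gamma)$ lattice points. In particular, a fixed dilation of $B$ changes $D(B)$ by a bounded factor. Second, if $V$ is the span of $K\cap\Gamma$, then
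\begin{equation}\label{eq:volume}
\#(K\cap\Gamma)\asymp\vol_V(K\cap V),
\end{equation}
where $\vol_V$ gives $\Gamma\cap V$ covolume one. The lower bound follows by averaging over translates of $\frac12K\cap V$. The upper bound holds because $(d+1)K\cap V$ contains a fundamental domain of $\Gamma\cap V$.

By the \emph{order} of a real number $z$ we mean $\lceil\log_2|z|\rceil\in\Z\cup\{-\infty\}$.

\begin{lemma}\label{lem:slab}
Let $G=K\cap\Gamma$, let $L$ be a linear form, and put $G_\theta:=\{\xi\in G:|L(\xi)|\le\theta\}$ for $\theta>0$.
\begin{enumerate}
\item[(a)] If $G_\theta$ and $G$ have the same span, then $\#G\gg\theta^{-1}\max_G|L|\cdot\#G_\theta$.
\item[(b)] Let $Y\ge2$. There are $O(\log Y)$ integers $t$ such that $L$ takes a value of order $t$ on $G$ and $\#G_{2^t}\ge\#G/Y$. In particular, the values of $L$ on $G$ have $O(\log(2\#G))$ different orders.
\end{enumerate}
\end{lemma}

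\begin{proof}
(a) Let $V$ be the common span, and let $M=\max_G|L|$ be attained at $\xi_0$. We may assume $M>0$. Put $K'=\{\xi\in K\cap V:|L(\xi)|\le\theta\}$. The sets $K'+(3j\theta/M)\xi_0$, for integers $0\le j\le M/(3\theta)$, are disjoint and lie in $2K\cap V$. So $\vol_V(K\cap V)\gg(M/\theta)\vol_V(K')$. Now apply \eqref{eq:volume} to both bodies.

(b) The spans of the sets $G_{2^t}$ are nested, so there are at most $d+2$ of them. Suppose that $t<t'$ are two of the integers in question and give the same span. By (a), applied to $G_{2^{t'}}$ in place of $G$,
$$
\#G\ge\#G_{2^{t'}}\gg2^{t'-t}\,\#G_{2^t}\ge2^{t'-t}\,\#G/Y.
$$
Hence $t'-t\ll\log Y$. For the last assertion take $Y=2\#G$.
\end{proof}

Fix real Schwartz functions $\phi^\pm$ on $\R^d$ and a constant $C_0\ge1$ with these properties. The function $\phi^+$ is non-negative, is at least $1$ on $[-2,2]^d$, and has Fourier transform supported in $[-1,1]^d$. The function $\phi^-$ has integral $1$, is non-positive outside $[-1,1]^d$, and has Fourier transform supported in $[-C_0,C_0]^d$. To construct them, take a real Schwartz function $g$ with $g(0)\neq0$ and $\widehat g$ compactly supported. Then suitable positive multiples of $g(\varepsilon u)^2$ and $(1-\sum u_i^2)\,g(u/\varepsilon)^2$ will do, for small $\varepsilon$.

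Write $e(z)=e^{2\pi iz}$. For a box $B$ with half-sides $s=(s_1,\dots,s_d)$, Poisson summation gives
\begin{equation}\label{eq:poisson}
F^\pm_B(u):=\frac1{s_1\cdots s_d}\sum_{v\in\Lambda}\phi^\pm\Big(\frac{v-u}{s}\Big)=\sum_{\xi\in\Lambda^*}\widehat{\phi^\pm}(s\xi)\,e(-\xi\cdot u),
\end{equation}
where multiplication and division by $s$ are coordinatewise.

\begin{lemma}\label{lem:box}
Let $B$ be a box.
\begin{enumerate}
\item[(a)] $1/D(B)\asymp\vol(B)/\#(B\cap\Lambda)$.
\item[(b)] $\mu(E(B))\ll D(B)^{-1}\sum_{\xi\in B^*\cap\Lambda^*}|\widehat\mu(\xi)|$ for any probability measure $\mu$ on $\R^d/\Lambda$.
\item[(c)] If $D(B)>1$ and $t\ge1$, then $D(t^{-1}B)\gg t\,D(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Evaluating $F_B^+(0)$ in two ways gives $\#(B\cap\Lambda)\ll\vol(B)D(B)$. The same inequality for $B^*$ and $\Lambda^*$ is the reverse bound. This proves (a).

If $u\in B+\Lambda$, then at least $\#(B\cap\Lambda)$ vectors $v\in\Lambda$ satisfy $v-u\in2B$. So the non-negative function $F_B^+$ is $\gg D(B)$ on $E(B)$. Integrating \eqref{eq:poisson} gives (b).

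For (c), let $V\ne\{0\}$ be the span of $B^*\cap\Lambda^*$ and apply \eqref{eq:volume} to $B^*\cap V$ and $tB^*\cap V$.
\end{proof}

\subsection{Weights of small energy}

\begin{proposition}\label{prop:weights}
For every finite family $\cF$ of boxes there is $\nu:\cF\to[0,1]$ whose total mass $|\nu|:=\sum_B\nu(B)$ satisfies
$$
|\nu|\gg\cC(\cF)\qquad\text{and}\qquad\sum_{B,B'\in\cF}\nu(B)\nu(B')\,D(B\vee B')\ll|\nu|.
$$
\end{proposition}

Choose $\rho$ such that all members of $\cF$ lie in $[-\rho,\rho]^d$, and put $\Gamma=\rho\Lambda^*$. For $x\in\N_0^d$, where $\N_0=\{0,1,2,\dots\}$, let
$$
B_x:=\prod_i[-\rho2^{-x_i},\rho2^{-x_i}],\qquad G(x):=\{\xi\in\Gamma:|\xi_i|\le2^{x_i}\text{ for all }i\},
$$
and $D(x):=\#G(x)=D(B_x)$. We order $\N_0^d$ coordinatewise, write $x\wedge x'$ for the coordinatewise minimum, and put $\one=(1,\dots,1)$. We say that $w\le x$ is \emph{stable in} $x$ if
$$
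D\big(x\wedge(w+s\one)\big)\le2^{s/2}D(w)\qquad\text{for all }s\in\N_0.
$$

\begin{lemma}\label{lem:stable}
For each $x$ there is a collection $\cV(x)$ of $O(1)$ subspaces of $\R^d$ with the following property. If $w$ is stable in $x$, then some $V\in\cV(x)$ satisfies
$$
G(w)\subset V\qquad\text{and}\qquad\#(G(x)\cap V)\ll D(w).
$$
Moreover, each $V\in\cV(x)$ is spanned by $G(x)\cap V$.
\end{lemma}

\begin{proof}
Let $V\neq\{0\}$ be a subspace spanned by $G(x)\cap V$, and let $1\le i\le d$. Let $\theta_i\ge0$ be the least number such that $\{\xi\in G(x)\cap V:|\xi_i|\le\theta_i\}$ spans $V$. Let $V_i$ be the span of $\{\xi\in G(x)\cap V:|\xi_i|<\theta_i\}$. This is a proper subspace of $V$, and it is spanned by its points in $G(x)$. Define $\cV(x)$ to be the smallest collection that contains the span of $G(x)$ and is closed under the operations $V\mapsto V_i$. It has at most $1+d+\dots+d^d$ members.

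Let $w$ be stable in $x$, and let $V$ be a minimal member of $\cV(x)$ containing $G(w)$. We may assume $V\ne\{0\}$. By minimality $G(w)\not\subset V_i$, and so $2^{w_i}\ge\theta_i$, for every $i$. Let $s\in\N_0$ be least such that $G(x)\cap V\subset G(w+s\one)$. By stability,
\begin{equation}\label{eq:stab}
\#(G(x)\cap V)\le2^{s/2}D(w).
\end{equation}
If $s\ge1$, then $|\xi_i|>2^{w_i+s-1}$ for some $i$ and some $\xi\in G(x)\cap V$. For this $i$, the set $\{\xi\in G(x)\cap V:|\xi_i|\le2^{w_i}\}$ contains $G(w)$, and it spans $V$ because $2^{w_i}\ge\theta_i$. Lemma~\ref{lem:slab}(a) gives $\#(G(x)\cap V)\gg2^sD(w)$. Comparing with \eqref{eq:stab} we get $s\ll1$, and then \eqref{eq:stab} is the required bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weights}]
For $B\in\cF$ choose $x(B)\in\N_0^d$ with $B\subset B_{x(B)}\subset2B$. Given $\nu:\cF\to[0,1]$, put
$$
p(u):=\sum_{B:\,x(B)\ge u}\nu(B)\qquad(u\in\N_0^d).
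$$
By compactness we may choose $\nu$ of maximal mass subject to
\begin{equation}\label{eq:spread}
p(u)\le1/D(u)\qquad\text{for all }u\in\N_0^d.
\end{equation}
Call $u$ \emph{reduced} if, for each $i$, either $u_i=0$ or $\xi_i$ has order $u_i$ for some $\xi\in G(u)$. For every $u$ there is a reduced $\bar u\le u$ with $G(\bar u)=G(u)$. We claim that
\begin{equation}\label{eq:energy}
\sum_{u\text{ reduced}}D(u)\,p(u)^2\ll|\nu|.
\end{equation}

For $u\le x$, choose $t\in\N_0$ to maximise $2^{-t/2}D(x\wedge(u+t\one))$, and put
$$
w=w(u,x):=x\wedge(u+t\one),\qquad k(u,x):=\big\lfloor\log_2\big(D(w)/D(u)\big)\big\rfloor\ge0.
$$
Since $x\wedge(w+s\one)=x\wedge(u+(t+s)\one)$, the point $w$ is stable in $x$. Comparison with $t=0$ gives $D(w)\ge2^{t/2}D(u)$, so $t\le2k(u,x)+1$. Write $p(u)=\sum_{k\ge0}p_k(u)$, where $p_k(u)$ is the mass of those $B$ with $x(B)\ge u$ and $k(u,x(B))=k$. We estimate $p_k$ in two ways.

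First fix $u$ and $k$. If $k(u,x)=k$, then $x\ge w$ for some $w$ with $u\le w\le u+(2k+1)\one$ and $D(w)\ge2^kD(u)$. Applying \eqref{eq:spread} to these $w$ gives
\begin{equation}\label{eq:first}
D(u)\,p_k(u)\le(2k+2)^d\,2^{-k}.
\end{equation}

Next fix $x$ and $k$, and let $u\le x$ be reduced with $k(u,x)=k$. By Lemma~\ref{lem:stable}, applied to $w(u,x)$, there is $V\in\cV(x)$ with $G(u)\subset G(x)\cap V$ and $\#(G(x)\cap V)\ll2^kD(u)$. Apply Lemma~\ref{lem:slab}(b) to $G(x)\cap V$ and the form $\xi_i$, with $Y\asymp2^k$. It shows that, for given $V$, the coordinate $u_i$ has $O(k+1)$ possible values. So there are $O((k+1)^d)$ such $u$. Summing over $x=x(B)$ with the weights $\nu(B)$ gives
\begin{equation}\label{eq:second}
\sum_{u\text{ reduced}}p_k(u)\ll(k+1)^d\,|\nu|.
\end{equation}

By the Cauchy--Schwarz inequality, $p(u)^2\ll\sum_k(k+1)^2p_k(u)^2$. Hence, by \eqref{eq:first} and \eqref{eq:second}, the left side of \eqref{eq:energy} is $\ll\sum_k(k+1)^{2d+2}2^{-k}|\nu|\ll|\nu|$. This proves the claim.

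For $B,B'\in\cF$ there is a reduced $u\le x(B)\wedge x(B')$ with $D(u)=D(x(B)\wedge x(B'))$, and $D(B\vee B')\ll D(u)$ by \eqref{eq:doubling}. So \eqref{eq:energy} implies the second assertion of the proposition.

Finally, let $B\in\cF$. Since $\nu(B)$ cannot be increased, equality holds in \eqref{eq:spread} for some $u\le x(B)$. It then holds for $\bar u$ as well. Thus the boxes $B_u$ with $u$ reduced and $p(u)=1/D(u)$ cover $\cF$. For these $u$ we have $1/D(u)=D(u)p(u)^2$, so \eqref{eq:energy} gives $\cC(\cF)\ll|\nu|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}
We may assume $\cF\neq\varnothing$. Take $\nu$ from Proposition~\ref{prop:weights} and put $F=\sum_B\nu(B)F_B^-$. Then $F\le0$ outside $E(\cF)$. By \eqref{eq:poisson}, $F(u)=\sum_{\xi\in\Sigma}c_\xi\, e(-\xi\cdot u)$, where
$$
c_0=|\nu|\qquad\text{and}\qquad|c_\xi|\ll\sum_{B:\,\xi\in C_0B^*}\nu(B)\le|\nu|.
$$
By \eqref{eq:doubling} it follows that
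$$
\sum_\xi|c_\xi|^2\ll\sum_{B,B'}\nu(B)\nu(B')D(B\vee B')\ll|\nu|.
$$
Suppose that \eqref{eq:orth} holds with $\varepsilon_0$ small enough. Taking $\xi_0=0$ gives $\int F\,d\mu\ge|\nu|/2$. Using $2|c_\xi c_{\xi_0}|\le|c_\xi|^2+|c_{\xi_0}|^2$ gives $\int F^2d\mu\le(1+\varepsilon_0)\sum|c_\xi|^2\ll|\nu|$. Therefore
$$
\tfrac14|\nu|^2\le\Big(\int_{E(\cF)}F\,d\mu\Big)^2\le\mu(E(\cF))\int F^2d\mu\ll\mu(E(\cF))\,|\nu|.
$$
This proves (b). Haar measure satisfies \eqref{eq:orth}, which gives the lower bound in (a). The upper bound follows from Lemma~\ref{lem:box}(b), applied to the members of a cover.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

We now take $\Lambda=\Lambda_\al$ as in \eqref{eq:lattice}. Then
$$
\Lambda^*=\{(\bp-\by\al^T,\by):\ \bp\in\Z^m,\ \by\in\Z^n\},
$$
and $\Phi_\al(H,\br)\asymp1/D(B(H,\br))$ by Lemma~\ref{lem:box}(a). We embed $\T^n$ in $\R^d/\Lambda$ by $\ga\mapsto(\bm0,\ga)$. Thus $\ga\in E(B(H,\br))$ means that $\ba\al-\bb-\ga\in R(\br)$ for some $(\ba,\bb)$ with $|\ba|_\et\le H$. The measure $\mu$ becomes a measure on $\R^d/\Lambda$ whose Fourier coefficient at $\xi=(\bp-\by\al^T,\by)$ is $\widehat\mu(\by)$.

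In this section implied constants may depend on $\mu$ and on the weights. We may assume that the exponent of decay satisfies $\delta\le1$. Then
\begin{equation}\label{eq:decay}
|\widehat\mu(\xi)|\ll(1+|\xi|)^{-\delta}\qquad\text{for }\xi\in\Lambda^*\text{ with }|\xi_1|,\dots,|\xi_m|\le2C_0 .
\end{equation}
We also note that
\begin{equation}\label{eq:hyper}
\mu\{\ga:\ \by\cdot\ga\equiv c\bmod 1\}=0\qquad(\by\in\Z^n\setminus\{\bm0\},\ c\in\R),
\end{equation}
because a measure on the circle whose Fourier coefficients tend to zero has no atoms.

\subsection{Crowded boxes}
Below, $Z$ ranges over $2,4,8,\dots$, and $Q_Z:=\Lambda^*\cap[-Z,Z]^d$. From the form of $\Lambda^*$ we see that $\#Q_Z\le(2Z+1)^d$. We call a box $B=B(H,\br)$ with $H\ge1$ \emph{$Z$-crowded} if
$$
\#(B^*\cap Q_Z)>Z^{\delta/2}.
$$

\begin{lemma}\label{lem:crowded}
If $\cF$ is a finite family of $Z$-crowded boxes, then
$$
\cC(\cF)+\mu(E(\cF))\ll Z^{-\delta^2/(2d)}(\log Z)^d .
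$$
\end{lemma}

\begin{proof}
For $B\in\cF$ let $M_i(B)$ be the maximum of $|\xi_i|$ on $B^*\cap Q_Z$. Sort the boxes according to the orders of $M_1(B),\dots,M_d(B)$. By Lemma~\ref{lem:slab}(b), applied to $Q_Z$, there are $O((\log Z)^d)$ classes.

Let $S$ be the join of a class. If $B,B'$ are in the class, then $M_i(B)\le2M_i(B')$ for all $i$, and so $B^*\cap Q_Z\subset2B'^*$. Hence $B^*\cap Q_Z\subset2S^*$, and $D(S)\gg Z^{\delta/2}$ by \eqref{eq:doubling}. This bounds $\cC(\cF)$.

The $k$th shortest vector $\xi$ of $\Lambda^*$ satisfies $1+|\xi|\gg k^{1/d}$. So Lemma~\ref{lem:box}(b) and \eqref{eq:decay} give
$$
\mu(E(S))\ll D(S)^{-1}\sum_{k\le D(S)}k^{-\delta/d}\ll D(S)^{-\delta/d}.
$$
Summing over the classes bounds $\mu(E(\cF))$.
\end{proof}

\begin{lemma}\label{lem:sparse}
Let $\cF$ be a finite family of boxes $B(H,\br)$, none of which is $Z$-crowded, and let $\Sigma$ be as in Theorem~\ref{thm:cover}. Then for every $\xi_0\in\Lambda^*$,
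$$
\#\big(\Sigma\cap(\xi_0+Q_Z)\big)\ll Z^{\delta/2}(\log Z)^d .
$$
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:slab}(b) to the lattice $\Lambda^*\times\Z$, the body $[-Z,Z]^d\times[-1,1]$ and the form $(\zeta,h)\mapsto\zeta_i+h\xi_{0,i}$. It shows that the $i$th coordinate has $O(\log Z)$ orders on $\xi_0+Q_Z$. Sort the points of $\Sigma\cap(\xi_0+Q_Z)$ by the orders of their coordinates. This gives $O((\log Z)^d)$ classes.

Fix $\xi$ in a class, and $B\in\cF$ with $\xi\in C_0B^*$. Any $\xi'$ in the same class lies in $2C_0B^*$. Hence $\xi'-\xi\in3C_0(B^*\cap[-Z,Z]^d)$. By \eqref{eq:doubling}, the class has $O(Z^{\delta/2})$ elements.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for $\mu$ in the summable case}
Let $(H_k,\br_k)$ satisfy \eqref{eq:summable} and put $S_k=B(H_k,\br_k)$, so that $\sum1/D(S_k)<\infty$. If $\ga\in W_\al(\cT)$, then infinitely many points $(\ba,\ba\al-\bb-\ga)$ lie in $\bigcup_kS_k$. Each $S_k$ contains only finitely many of them. Hence $W_\al(\cT)\subset\limsup_kE(S_k)$.

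Fix $Z_0$. If $S_k$ is not $Z$-crowded for any $Z\ge Z_0$, then
$$
\sum_{\xi\in S_k^*\cap\Lambda^*}(1+|\xi|)^{-\delta}\ll Z_0^d+\sum_{Z\ge Z_0}Z^{-\delta/2}\ll Z_0^d,
$$
and so $\mu(E(S_k))\ll Z_0^d/D(S_k)$ by Lemma~\ref{lem:box}(b). By the Borel--Cantelli lemma, $\mu$-almost every point lies in only finitely many of these sets $E(S_k)$. The bound of Lemma~\ref{lem:crowded} on the measure extends to countable families, so it applies to the remaining $k$. We conclude that
$$
\mu(W_\al(\cT))\ll\sum_{Z\ge Z_0}Z^{-\delta^2/(2d)}(\log Z)^d .
$$
Letting $Z_0\to\infty$ gives $\mu(W_\al(\cT))=0$.

\subsection{Proof of Theorem~\ref{thm:main} for $\mu$ in the non-summable case}
For $\bj\in\N_0^n$ write $2^{-\bj}=(2^{-j_1},\dots,2^{-j_n})$. For $h\in\N_0$, the set $\{\bj:2^{-\bj}\in T_{2^h}\}$ has finitely many minimal elements, like any subset of $\N_0^n$ (Dickson's lemma). Let $\cD_h$ consist of the boxes $B(2^h,2^{-\bj})$ with $\bj$ minimal. Since $T_{2^h}$ is solid and relatively open, it contains the corresponding rectangles $R(2^{-\bj})$ and is covered by their doubles. Define
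$$
\kappa:=\lim_{h\to\infty}\ \sup_{h'\ge h}\ \cC(\cD_h\cup\dots\cup\cD_{h'}),\qquad W^*:=\T^n\cap\limsup_{h\to\infty}E(\cD_h).
$$
Neither depends on $\mu$.

\medskip
\noindent\emph{Step 1: $\kappa>0$.} Suppose that $\kappa=0$. Then there are integers $0=h_0<h_1<\cdots$ such that $\bigcup_{h_i\le h<h_{i+1}}\cD_h$ has a finite cover $\cS_i$ with $\sum_{S\in\cS_i}1/D(S)\le2^{1-i}$. Discard unused members of $\cS_i$, and replace each remaining $S$ by the join of the boxes that it covers. This does not increase $1/D(S)$, and now $S$ has the form $B(H,\br)$. Replace $H$ by $2H$ and each $r_i$ by $\min\{1,2r_i\}$. The resulting pairs satisfy \eqref{eq:summable}, contrary to assumption.

\medskip
\noindent\emph{Step 2: $\mu(W^*)\ge c\kappa$, where $c>0$ depends only on $d$.} Let $Z_h$ be the least norm of a non-zero $\zeta\in\Lambda^*$ such that
\begin{equation}\label{eq:thin}
|\zeta_j|\le2C_0\,2^{-h\eta_j}\qquad(1\le j\le m).
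\end{equation}
As $\al$ is irrational, no non-zero vector of $\Lambda^*$ has its first $m$ coordinates all zero. Hence $Z_h\to\infty$.

Let $h$ be large, and choose $h'$ with $\cC(\cD_h\cup\dots\cup\cD_{h'})\ge\kappa/2$. A box in this family can be $Z$-crowded only if $Z\ge Z_h$. By Lemma~\ref{lem:crowded}, the boxes that are $Z$-crowded for some $Z$ have total content at most $\kappa/4$. So the family $\cF$ of the other boxes has $\cC(\cF)\ge\kappa/4$.

Let $\Sigma$ be the set attached to $\cF$. The difference of two points of $\Sigma$ satisfies \eqref{eq:thin}. So, by \eqref{eq:decay} and Lemma~\ref{lem:sparse}, for every $\xi_0\in\Sigma$,
$$
\sum_{\xi\in\Sigma\setminus\{\xi_0\}}|\widehat\mu(\xi-\xi_0)|\ll\sum_{Z\ge Z_h}Z^{-\delta/2}(\log Z)^d .
$$
Thus \eqref{eq:orth} holds when $h$ is large. Theorem~\ref{thm:cover}(b) now gives $\mu\big(\bigcup_{i\ge h}E(\cD_i)\big)\ge c\kappa$ with $c=c(d)$. It remains to let $h\to\infty$.

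\medskip
\noindent\emph{Step 3: $\mu(W^*)=1$.} Let $g\ge0$ be a trigonometric polynomial on $\T^n$ with $\int g\,d\mu>0$. The normalisation of $g\mu$ also has Fourier decay. So Step~2 gives
$$
\int_{W^*}g\,d\mu\ge c\kappa\int g\,d\mu .
$$
The indicator function of $\T^n\setminus W^*$ is a limit in $L^1(\mu)$ of non-negative trigonometric polynomials. Hence $0\ge c\kappa\,\mu(\T^n\setminus W^*)$.

\medskip
\noindent\emph{Step 4: $\mu(W^*\setminus W_\al(\cT))=0$.} Let $\ga$ lie in this difference. For infinitely many $h$ there is $(\ba,\bb)$ with $|\ba|_\et\le2^h$ and $\ba\al-\bb-\ga\in T_{2^h}$. Since $\ga\notin W_\al(\cT)$, only finitely many pairs occur. So a single vector $\bz=\ba\al-\bb-\ga$ lies in every $T_H$.

If no coordinate of $\bz$ were zero, all the targets would contain a fixed neighbourhood of $\bm0$. Density of the orbit would then give $\ga\in W_\al(\cT)$. Hence $\gamma_i\equiv(\ba\al)_i\bmod1$ for some $i$ and $\ba$. By \eqref{eq:hyper}, such $\ga$ form a $\mu$-null set. Therefore $\mu(W_\al(\cT))=1$.

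\subsection{Proof of Theorem~\ref{thm:main} for manifolds}\label{sec:manifolds}
It suffices to work near a point $\bx_0$ at which the parametrisation $\bff$ is nondegenerate, with derivatives up to order $l$. If $l=1$, then $\bff$ is a submersion near $\bx_0$. Preimages of null sets are then null, and the result follows from the case $\mu=\lambda$.

Let $l\ge2$. For each unit vector $\bm\omega\in\R^n$ there are a direction $\bv$ and $1\le j\le l$ with $\partial_\bv^j(\bm\omega\cdot\bff)(\bx_0)\ne0$. By compactness of the sphere, there are a closed ball $U_0$ about $\bx_0$ and $c>0$ such that, for each $\bm\omega$, some such $\bv$ and $j$ satisfy $|\partial_\bv^j(\bm\omega\cdot\bff)|\ge c$ throughout $U_0$.

Let $\chi$ be a smooth probability density supported in $U_0$ and positive near $\bx_0$. Take $\bm\omega$ in the direction of $\by$ and integrate along lines parallel to $\bv$. Use van der Corput's lemma \cite[Chapter~VIII, \S1.2]{Stein} if $j\ge2$, and one integration by parts if $j=1$. This gives
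$$
\Big|\int e(-\by\cdot\bff(\bx))\,\chi(\bx)\,d\bx\Big|\ll|\by|^{-1/l}\qquad(\by\in\Z^n\setminus\{\bm0\}).
$$
So the image of $\chi(\bx)\,d\bx$ in $\T^n$ has Fourier decay, and the result follows from the statement for measures.\qed

\subsection{Proof of Corollaries~\ref{cor:balls} and \ref{cor:bad} using Theorem~\ref{thm:main}}
For irrational $\al$, the first assertion of Corollary~\ref{cor:balls} is immediate. Otherwise $\by\al^T\in\Z^m$ for some $\by\in\Z^n\setminus\{\bm0\}$. Then $W_\al(\psi)\subset\{\ga:\by\cdot\ga\in\Z\}$, since $\psi\to0$. This set is null on every nondegenerate manifold, by \eqref{eq:hyper} and \S\ref{sec:manifolds}. Part (a) now follows from the Borel--Cantelli lemma for $\lambda$. Part (b) follows from Theorem~\ref{thm:kurzweil}. Here we may assume $\psi\to0$, since replacing $\psi(q)$ by $\min\{\psi(q),q^{-m/n}\}$ preserves divergence.

For Corollary~\ref{cor:bad}, let $\cT_c$ be the family $T_H=\{\bz\in[-1,1]^n:|\bz|_\bt<c/H\}$. Let $B_k=B(2^k,(2^{-k\tau_i})_i)$. Then $\vol(B_k)=2^d$, so $D(B_k)\asymp P_k$. If $\sum1/P_k<\infty$, then bounded enlargements of the $B_k$ show that $\cT_c$ is $\al$-summable for every $c$. So the lower limit is almost everywhere infinite.

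Suppose that $\sum1/P_k=\infty$, and let $\beta$ be the smallest of all the weights. Then $\al$ is irrational, for otherwise the multiples of a non-zero vector $(\bm0,\by)\in\Lambda^*$ would give $D(B_k)\ge2^{\beta k}/|\by|$. It remains to show that $\cT_c$ is not $\al$-summable for any $0<c\le1$.

If it were, then a fixed dilation of the boxes in \eqref{eq:summable} would give boxes $S$ with $\sum1/D(S)<\infty$ such that each $B_k$ lies in one of them. A given $S$ contains finitely many $B_k$. If $k_1$ and $k_2$ are the least and greatest such $k$, then
$$
B_k\subset2^{-\beta\min\{k-k_1,\,k_2-k\}}S\qquad(k_1\le k\le k_2).
$$
All but finitely many $S$ have $D(S)>1$. For these, Lemma~\ref{lem:box}(c) gives $\sum_{B_k\subset S}1/D(B_k)\ll1/D(S)$. Hence $\sum1/P_k<\infty$, a contradiction.\qed

\section{Proof of Theorem~\ref{thm:mult} using Theorem~\ref{thm:main}}\label{sec:proofmult}

Now $m=1$ and $n\ge2$, and implied constants may depend on $n$ and $\al$. We have $W^\times_\al(\psi)=W_\al(\cT)$ for the family
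$$
T_H=\{\bz\in[-1,1]^n:\ |z_1\cdots z_n|<\psi(H)\}.
$$
Write $|\bj|_1=\sum_i|j_i|$ and
$$
B[k,\bj]:=B(2^k,2^{-\bj}),\quad\Delta_\ell:=\{\bj\in\N_0^n:|\bj|_1=\ell\},\quad\cF(k,\ell):=\{B[k,\bj]:\bj\in\Delta_\ell\}.
$$
Then $\#\Delta_\ell\asymp(\ell+1)^{n-1}$, and within $[-1,1]^n$ we have
\begin{equation}\label{eq:sandwich}
\{|z_1\cdots z_n|\le2^{-\ell-n}\}\ \subset\ \bigcup_{\bj\in\Delta_\ell}R(2^{-\bj})\ \subset\ \{|z_1\cdots z_n|\le2^{-\ell}\}.
\end{equation}

Suppose first that \eqref{eq:gal} converges. We may assume $\psi(q)\ge q^{-2}$. By \eqref{eq:sandwich}, $T_{2^k}$ is covered by $O((k+1)^{n-1})$ rectangles of volume $O(\psi(2^k))$. Taking these with $H=2^{k+1}$ shows that $\cT$ is $\al$-summable. This proves the last assertion of the theorem. The equivalence of (i) and (ii) is immediate from Theorem~\ref{thm:main}.

Next we express (iii) in terms of content. For $k\ge1$ put
$$
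\ell_k:=k+\lceil(n-1)\log_2k\rceil,\qquad\kappa_k:=\cC(\cF(k,\ell_k)).
$$
The members of $\cF(k,\ell_k)$ have volume $\asymp k^{1-n}$. Let $\ell\le\ell'$, and suppose that $\cS$ covers all but $X$ members of $\cF(k,\ell')$. Stretch each $S\in\cS$ by the factor $2^{\ell'-\ell}$ in the coordinate $z_1$. The injection $\bj\mapsto\bj+(\ell'-\ell)\be_1$ from $\Delta_\ell$ to $\Delta_{\ell'}$ shows that the stretched boxes cover all but at most $X$ members of $\cF(k,\ell)$. So, by Lemma~\ref{lem:box}(a),
\begin{equation}\label{eq:stretch}
\cC(\cF(k,\ell))\ll2^{\ell'-\ell}\sum_{S\in\cS}\frac1{D(S)}+2^{k-\ell}X .
\end{equation}
By \eqref{eq:doubling}, $\cC(\cF(k,\ell))$ changes by a bounded factor when $k$ or $\ell$ changes by one.

If $2^k>2C_0$, then $\lambda(E(\cF(k,\ell)))\asymp\cC(\cF(k,\ell))$. Indeed, $\widehat\lambda(\xi)=0$ for all non-zero $\xi\in\Lambda^*$ with $|\xi_1|<1$, so this follows from Lemma~\ref{lem:box}(b) and Theorem~\ref{thm:cover}(b). By \eqref{eq:sandwich}, it follows that $\lambda(U_N(\al))\asymp\kappa_k$ when $k$ is large and $2^{k-1}<N\le2^k$. Thus (iii) is equivalent to
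\begin{equation}\label{eq:kappa}
\liminf_{k\to\infty}\kappa_k>0.
\end{equation}

\subsection{The equivalence of (i) and (iii)}
If (iii) fails, choose integers $N_i$ with $N_{i}\ge2N_{i-1}$ and $\lambda(U_{N_i}(\al))\le2^{-i}$, where $N_0=0$. Put $\psi=\psi_0(N_i)$ on $(N_{i-1},N_i]$. Each of these intervals contributes $\gg1$ to \eqref{eq:gal}. On the other hand, $W^\times_\al(\psi)\subset\limsup_iU_{N_i}(\al)$ is null. So (i) fails.

Conversely, assume \eqref{eq:kappa}. Suppose, for a contradiction, that \eqref{eq:gal} diverges and $\cT$ is $\al$-summable.

\medskip
\noindent\emph{Step 1: choice of scales.} Let $L_k$ be the least integer $L\ge\ell_k$ with $2^{-L}<\psi(2^k)$. The sequence $L_k$ is non-decreasing and unbounded, and
$$
\varepsilon_k:=2^{\ell_k-L_k}\asymp\min\{1,\,2^kk^{n-1}\psi(2^k)\},\qquad\text{so}\qquad\sum_k\varepsilon_k=\infty .
$$
While $L_k$ stays constant, $\varepsilon_k$ at least doubles at each step. Also, the terms with $L_k>2\ell_k$ have a finite sum. Hence
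\begin{equation}\label{eq:divK}
\sum_{k\in\cK}\varepsilon_k=\infty,\qquad\text{where }\cK:=\{k:\ L_k<L_{k+1},\ L_k\le2\ell_k\}.
\end{equation}
The map $k\mapsto L_k$ is injective on $\cK$.

\medskip
\noindent\emph{Step 2: shrinking the cover.} Round the boxes in \eqref{eq:summable} up to boxes $S=B[h,\bs]$, and discard the finitely many with $D(S)=1$. We obtain a family $\cS$ with $\sum_{S\in\cS}1/D(S)<\infty$. It covers $\cF(k,L_k)$ for all large $k$, because $2^{-\bj}\in T_{2^k}$ for $\bj\in\Delta_{L_k}$.

Fix a large number $M_0$. For $k\in\cK$ let $\cS_k$ consist of those $S=B[h,\bs]\in\cS$ with $h\ge k$ and $M:=L_k-|\bs|_1\ge0$. For such $S$ put
$$
\sigma=\sigma(S,k):=\begin{cases}0&\text{if }M<M_0,\\ \min\{h-k,\lfloor\sqrt M\rfloor\}&\text{if }M\ge M_0.\end{cases}
$$
Note that $2^{-\sigma}S=B[h-\sigma,\bs+\sigma\one]$ and $h-\sigma\ge k$. Let $A_k:=\sum_{S\in\cS_k}1/D(2^{-\sigma}S)$. For fixed $S$, both $h-k$ and $M$ are injective functions of $k\in\cK$. So $\sum_k2^{-\sigma(S,k)}\ll M_0$, and Lemma~\ref{lem:box}(c) gives
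\begin{equation}\label{eq:Ak}
\sum_{k\in\cK}A_k<\infty.
\end{equation}

\medskip
\noindent\emph{Step 3: few boxes are lost.} For large $k\in\cK$, let $J$ be the set of $\bj\in\Delta_{L_k}$ such that $B[k,\bj]$ lies in none of the boxes $2^{-\sigma}S$ with $S\in\cS_k$. We claim that
\begin{equation}\label{eq:lost}
\#J\ll M_0^{-1/2}k^{n-1}.
\end{equation}
For $\bj\in J$ choose $S=B[h,\bs]\in\cS_k$ with $\bj\ge\bs$. Then $M=|\bj-\bs|_1\ge M_0$. Choose $i$ with $j_i-s_i\ge M/n$, and the integer $p$ with $4^{p-1}<M\le4^p$. This partitions $J$ into sets $J_{i,p}$ with $4^p\ge M_0$.

Put $\bv=2^p(\one-n\be_i)$, whose coordinates sum to zero. Let $\bj\in J_{i,p}$, and let $t$ be an integer with $1\le t\le2^p/(4n^2)$. Since $M/n\ge tn2^p$ and $\sigma\le2^p$, we have
$$
\bj+t\bv\ge\bs+2^p\one\ge\bs+\sigma\one .
$$
Hence $\bj+t\bv\in\Delta_{L_k}\setminus J$. It follows that the translates $J_{i,p}+t\bv$, for integers $0\le t\le2^p/(4n^2)$, are disjoint subsets of $\Delta_{L_k}$. As $L_k\ll k$, this gives $\#J_{i,p}\ll2^{-p}k^{n-1}$. Summing over $i$ and $p$ proves \eqref{eq:lost}.

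\medskip
By \eqref{eq:stretch} and \eqref{eq:lost}, for all large $k\in\cK$ we have
$$
\kappa_k\ll A_k/\varepsilon_k+M_0^{-1/2},
$$
with a constant independent of $M_0$. If $M_0$ is large enough, \eqref{eq:kappa} gives $\varepsilon_k\ll A_k$. This contradicts \eqref{eq:divK} and \eqref{eq:Ak}. So $\cT$ is not $\al$-summable, and (i) follows from Theorem~\ref{thm:main}.

\subsection{Vectors satisfying \eqref{eq:mad}}
Such vectors are irrational. Otherwise Dirichlet's theorem in dimension $n-1$ would give $\|q\al\|\ll q^{-1/(n-1)}$ for infinitely many $q$.

In a cover of $\cF(k,\ell_k)$ we may replace each box by the join of the members that it contains. It then has the form $S=B[k,\bs]$. Put $M:=\ell_k-|\bs|_1$, so that $0\le M\ll k$. The box $S$ has volume $\asymp2^Mk^{1-n}$ and contains $\asymp(M+1)^{n-1}$ members of $\cF(k,\ell_k)$. So, to prove \eqref{eq:kappa}, it suffices to find, for all large $k$, a set $Y\subset\Delta_{\ell_k}$ with $\#Y\gg k^{n-1}$ such that
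\begin{equation}\label{eq:goal}
\frac1{D(S)}\gg\frac{(M+1)^{n-1}}{k^{n-1}}\qquad\text{whenever }\bs\le\bj\text{ for some }\bj\in Y.
\end{equation}

Suppose that, for some $A\ge n-1$,
\begin{equation}\label{eq:polylog}
\inf_{q\ge1}\ q(\log2q)^A\|q\alpha_1\|\cdots\|q\alpha_n\|>0.
\end{equation}
Let $S'=t^{-1}S$ have volume $ck^{-A}$, where $c>0$ is a small constant. Then $t\ge1$ and $t\gg2^{M/d}$. By \eqref{eq:polylog}, every point of $S'\cap\Lambda$ has first coordinate zero, so there are at most $3^n$ such points. Lemma~\ref{lem:box}(a) gives $D(S')\ll k^A$. By Lemma~\ref{lem:box}(c), either $D(S)=1$ or $D(S)\ll k^A/t$. Thus
\begin{equation}\label{eq:lower}
1/D(S)\gg\min\{1,\,2^{M/d}k^{-A}\}.
\end{equation}
For $A=n-1$ this implies \eqref{eq:goal} with $Y=\Delta_{\ell_k}$. So \eqref{eq:mad} implies (iii).

\subsection{Almost every vector}
Almost every $\al$ is irrational and, by the Borel--Cantelli lemma, satisfies \eqref{eq:polylog} with $A=n+1$. Then \eqref{eq:lower} gives \eqref{eq:goal} for $M\ge dA\log_2k$, whatever $Y$ is. To deal with smaller $M$, put
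$$
N=2^k,\qquad w=\Big\lfloor\frac{\log_2k}{4n}\Big\rfloor,\qquad Y_0=\Big\{\bj\in\Delta_{\ell_k}:\ \min_ij_i\ge\frac k{2n}\Big\}.
$$
For large $k$ we have $\#Y_0\gg k^{n-1}$. Let $X_k(\al)$ be the number of pairs $(q,\bj)$ with $1\le q\le N$, $\bj\in Y_0$ and
\begin{equation}\label{eq:pairs}
\|q\alpha_i\|\le r_i:=2^{w-j_i}\qquad(1\le i\le n).
\end{equation}
Let $Y$ be the set of $\bj\in Y_0$ that occur in no such pair.

Suppose that $\bs\le\bj\in Y$, and let $s_i'=\max\{s_i,j_i-w\}$. The box $B[k,\bs']$ lies in $S$, contains no non-zero point of $\Lambda$, and has volume $\gg2^{\min\{M,w\}}k^{1-n}$. So $1/D(S)\gg2^{\min\{M,w\}}k^{1-n}$. Since $2^w\gg k^{1/(4n)}$, this gives \eqref{eq:goal} for $M<dA\log_2k$.

It remains to show that, for almost every $\al$, we have $X_k(\al)\le\frac12\#Y_0$ for all large $k$. We estimate the second moment of $X_k$, with constants depending only on $n$. Let $g=\gcd(q,q')$. We use the standard bound
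\begin{equation}\label{eq:overlap}
\operatorname{meas}\{z\in\T:\ \|qz\|\le r,\ \|q'z\|\le r'\}\ll rr'+g\min\{r/q,\,r'/q'\}\qquad(0<r,r'<\tfrac12).
\end{equation}
It holds because $O(rq'+r'q+g)$ pairs of the intervals concerned meet, and each intersection has length at most $2\min\{r/q,r'/q'\}$.

Take two pairs $(q,\bj)$ and $(q',\bj')$, with radii $r_i$ and $r_i'$ as in \eqref{eq:pairs}. Then $\prod r_i=\prod r_i'=\varrho:=2^{nw-\ell_k}$. For large $k$ all the radii are at most $N^{-1/(3n)}$. Multiply \eqref{eq:overlap} over the $n$ coordinates and expand. The measure of the set of $\al\in\T^n$ for which both pairs satisfy \eqref{eq:pairs} is then
$$
\ll\varrho^2+\varrho\,N^{-1/(3n)}\,\frac gq+\varrho\,2^{-|\bj-\bj'|_1/2}\,\frac{g^2}{qq'}\,.
$$
The middle term bounds all mixed products, since each of the two terms in \eqref{eq:overlap} is at most $r$. For the last term, choose distinct indices $i,i'$ with $r_i\le r_i'$ and $r_{i'}\ge r'_{i'}$. These supply the factors $g/q$ and $g/q'$, and $\prod_i\min\{r_i,r_i'\}=\varrho\,2^{-|\bj-\bj'|_1/2}$.

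Writing $q=ga$ and $q'=ga'$, we find
$$
\sum_{q,q'\le N}\frac gq\ll Nk^2,\qquad\sum_{q,q'\le N}\frac{g^2}{qq'}\le\sum_{a,a'\ge1}\frac N{aa'\max\{a,a'\}}\ll N .
$$
Since $k^{n-1}N\varrho\le2^{nw}\le k^{1/4}$, it follows that
$$
\int_{\T^n}X_k^2\,d\lambda\ll(k^{n-1}N\varrho)^2+k^{2n}N^{1-1/(3n)}\varrho+k^{n-1}N\varrho\ll k^{1/2}.
$$
By Chebyshev's inequality, $\lambda\{X_k>\frac12\#Y_0\}\ll k^{1/2-2(n-1)}\le k^{-3/2}$. The Borel--Cantelli lemma now shows that almost every $\al$ satisfies \eqref{eq:kappa}. This completes the proof of Theorem~\ref{thm:mult}.\qed

\end{document}
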